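\documentclass[12pt,twoside]{amsart}

\usepackage{typearea,hyperref}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cv}{\CC_v}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\numberwithin{equation}{section}

\title[Integral Misiurewicz parameters]
{Integral Misiurewicz parameters of almost prime period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
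Let $d$ be a prime power, let $S$ be a finite set of places of $\QQ$
including the archimedean one, and let $\alpha$ be an algebraic number
for which $z\mapsto z^d+\alpha$ has infinite critical orbit.
Benedetto and Ih conjectured that only finitely many postcritically finite
parameters are $S$-integral relative to $(\alpha)$, and they proved this
when no conjugate of $\alpha$ is in the bifurcation locus.
We prove it for every such $\alpha$, for the parameters whose
tail length is at least $8$ and whose period has a bounded number of prime
factors. Both the tail length and the period may grow.
We also give a version over any number field, and a related theorem
for arbitrary polynomials.
The main tool is a Roth-type theorem on perfect powers among products
of algebraic numbers of very different heights.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $d\geq 2$ be an integer, and write $f_{d,c}(z):=z^d+c$.
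The parameter $c$ is \emph{postcritically finite}, or PCF, when the critical
point $0$ has finite forward orbit under $f_{d,c}$. It then has a \emph{type}
$(m,n)$, where the \emph{tail length} $m\geq 0$ is least such that
$f_{d,c}^m(0)$ is periodic, and the \emph{period} $n\geq 1$ is the exact
period of that point. If $m>0$, then in fact $m\geq 2$, and $c$ is called a
\emph{Misiurewicz parameter}. PCF parameters are algebraic integers, and they
are expected to behave much like roots of unity or singular moduli.
Baker, Ih, and Rumely \cite{BIR} showed that only finitely many roots of unity
are $S$-integral relative to a given non-torsion point of the multiplicative
group. This paper concerns the corresponding problem for PCF parameters.

The following notation will be in force in all sections.

\begin{tabbing}
\hspace{6mm} \= \hspace{15mm} \= \kill
\> $k$ \> a number field, and $\kbar=\Qbar$ an algebraic closure of it \\
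\> $M_k$ \> the set of places of $k$ \\
\> $S$ \> a finite subset of $M_k$ that contains every archimedean place \\
\> $\Cv$ \> the completed algebraic closure of the completion $k_v$ \\
\> $\mu$ \> the M\"obius function \\
\> $\omega(n)$ \> the number of distinct prime factors of $n$.
\end{tabbing}

Given $x,\alpha\in\kbar$, we call $x$ \emph{$S$-integral relative to $(\alpha)$}
if, for each $v\in M_k\smallsetminus S$, no $k$-conjugate of $x$ lies in the
same residue class of $\PP^1(\Cv)$ as a $k$-conjugate of $\alpha$.

Benedetto and Ih \cite[Conjecture~1.2]{BI} predicted that if $\alpha$ is not PCF,
then the set of PCF parameters that are $S$-integral relative to $(\alpha)$ is finite.
They proved this in \cite[Theorem~1.1]{BI} under the assumption that no complex
conjugate of $\alpha$ lies on the boundary of the multibrot set;
see \cite{PR} for quantitative work in the same direction.
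The assumption keeps PCF parameters away from $\alpha$, so that equidistribution
applies to the function $\log|x-\alpha|$. Without it, one must rule out a PCF
parameter of degree $D$ at a distance from $\alpha$ that is exponentially small in $D$.
For roots of unity this is done with linear forms in logarithms,
which have no known counterpart here.

We remove the assumption on $\alpha$ for the following parameters.

\begin{thm}\label{thm:main}
Let $d$ be a power of a prime $p$, let $k$ and $S$ be as above,
and let $\kappa$ be the degree over $\QQ$ of the Galois closure of $k$.
Let $\alpha\in\kbar$ be any parameter that is not PCF, and let $r\geq 1$.
Consider the Misiurewicz parameters whose type $(m,n)$ satisfies
\begin{itemize}
\item $\omega(n)\leq r$,
\item $m\geq 8+2\log_2\kappa$, and
\item $n\nmid m-1$, in case $p$ ramifies in $k$.
\end{itemize}
Only finitely many of them are $S$-integral relative to $(\alpha)$.
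\end{thm}

For example, take $d=2$ and $k=\QQ$. Then the theorem applies to every non-PCF
algebraic number $\alpha$, on the boundary of the Mandelbrot set or not,
and it covers all Misiurewicz parameters of prime period and tail length at least $8$.
The proof is unconditional, but it is not effective.
We stress that Theorem~\ref{thm:main} is not the whole conjecture;
the cases it leaves out are listed in Section~\ref{sec:conj}.

The Diophantine part of the proof works for every polynomial.
For $f\in k[z]$ of degree at least $2$ and $m,n\geq 1$, let
\[
\Phi_{f,n}(z):=\prod_{\ell|n}\big(f^{\ell}(z)-z\big)^{\mu(n/\ell)}
\quad\text{and}\quad
\Phi_{f,m,n}(z):=\frac{\Phi_{f,n}(f^m(z))}{\Phi_{f,n}(f^{m-1}(z))}
\]
be the dynatomic and generalized dynatomic polynomials \cite{Hutz}.
The roots of $\Phi_{f,m,n}$ are the preperiodic points of \emph{formal type} $(m,n)$.

\begin{thm}\label{thm:dynatomic}
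Let $f\in k[z]$ have degree at least $2$, let $\beta\in k$ be a point that is not
preperiodic, and let $r\geq 1$. For all but finitely many pairs of integers
$m,n\geq 1$ with $\omega(n)\leq r$, the number $\Phi_{f,m,n}(\beta)$ is not an $S$-unit,
and some point of formal type $(m,n)$ fails to be $S$-integral relative to $(\beta)$.
\end{thm}

For unrestricted $n$, this statement would follow either from Ih's conjecture on
preperiodic points \cite[Section~3]{BIR} or, when $m$ and $n$ are large, from the
conjecture of Ingram and Silverman \cite{IS} on doubly primitive divisors, as
amended in \cite{FG}.
When $n$ is fixed, it is a consequence of Siegel's theorem (compare \cite{FG}), and
when $m$ is fixed, it can be deduced from the work of Szpiro and Tucker \cite{ST}.
The case that $m$ and $n$ both grow is treated over number fields by Ghioca, Nguyen, and
Tucker \cite{GNT}, but conditionally on a conjecture of Vojta.
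For other results on $S$-units in orbits, see \cite{BOSS,Young}.

The proof of Theorem~\ref{thm:main} has two parts, and it does not use equidistribution.
First, we show that the Misiurewicz polynomials in question are irreducible.
The published results \cite{BeGo,BEK,Gok} concern periods at most $3$,
so we prove what we need, by applying the $p$-adic determinant method
(see \cite{HB}) on the dynatomic curve.
An $S$-integral parameter therefore makes the value of a whole Misiurewicz polynomial
at $\alpha$ an $S$-unit.

Second, we show that this cannot happen infinitely often.
The value is a product of factors $(f_{d,\alpha}^{m+\ell-1}(0)-\zeta f_{d,\alpha}^{m-1}(0))^{\pm1}$
indexed by divisors $\ell$ of $n$, where $\zeta$ is a root of unity.
Applying Roth's theorem to the largest factor would involve targets that lie in
a different number field for each $m$, and Vojta's theorem on moving targets
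\cite{Voj} does not allow this. We extract an $R$-th root instead, with $R$ a large
power of $d$. The $R$-th roots of all $S$-units lie in a single number field.
On the other hand, at a place where the critical orbit escapes, the $R$-th root of
the product is given by power series evaluated at points of very different heights.
Theorem~\ref{thm:power} says that these two facts are incompatible.
Its proof combines the construction used by Bombieri \cite{Bom} for values of
algebraic functions with Roth's method. The use of a covering to create many
points at infinity goes back to Siegel; see also \cite{CZ}.

The paper is organized in the following way.
Section~\ref{sec:prelim} collects the facts that we quote.
Section~\ref{sec:power} contains Theorem~\ref{thm:power}, and
Section~\ref{sec:orbit} applies it to orbits, proving Theorem~\ref{thm:dynatomic}.
We establish the irreducibility statement in Section~\ref{sec:galois}
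and deduce Theorem~\ref{thm:main} in Section~\ref{sec:finite}.
Section~\ref{sec:conj} describes what remains.

\section{Heights and Misiurewicz polynomials}\label{sec:prelim}

\subsection{Heights}
For a place $w$ of a number field $K$, let $|\cdot|_w$ extend the usual real or $p$-adic
absolute value on $\QQ$, and put $N_w:=[K_w:\QQ_w]/[K:\QQ]$. The product formula
reads $\sum_w N_w\log|x|_w=0$ for $x\in K^{\times}$.
We write $h$ for the absolute logarithmic Weil height. For a nonzero vector or
polynomial $P$, let $\|P\|_w$ be the largest absolute value of an entry or coefficient,
and let $h(P):=\sum_w N_w\log\|P\|_w$.

Let $f\in k[z]$ have degree $d\geq 2$, and suppose that $\beta\in k$ is not preperiodic.
By \cite{CS}, the canonical height $\hat h_f(\beta)$ is positive and is the weighted
sum of the local escape rates of $\beta$. Hence there are $v\in M_k$ and $0<\eta\leq 1$ with
\begin{equation}\label{eq:escape}
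h\big(f^i(\beta)\big)=d^i\hat h_f(\beta)+O(1)
\quad\text{and}\quad
N_v\log\big|f^i(\beta)\big|_v\geq\eta\, h\big(f^i(\beta)\big)
\end{equation}
for all large $i$.

We will use the lemmas of Siegel and Roth in the following forms;
see Theorem~2.9.19 and Lemma~6.3.7 of \cite{BoGu}.

\begin{lemma}\label{lem:siegel}
Consider at most $X$ homogeneous linear equations over a number field $K$,
each of height at most $H$, in $X'\geq 2[K:\QQ]X$ unknowns.
They have a nonzero solution in rational integers of absolute value at most $X'\exp(H)$.
\end{lemma}

\begin{lemma}\label{lem:roth}
Let $0<\vartheta\leq 1/2$, let $\xi\in\Qbar^{\sigma}$, and let
$\calN\in\Qbar[z_1,\ldots,z_\sigma]$ be nonzero, of degree at most $D_j$ in $z_j$.
Suppose that $D_{j+1}\leq\vartheta D_j$ for $j<\sigma$, and that
$\vartheta\min_j D_jh(\xi_j)\geq h(\calN)+4\sigma D_1$.
Then $\calN(\xi+y)$ contains a monomial $y^J$ with
$\sum_j J_j/D_j\leq 2\sigma\vartheta^{2^{1-\sigma}}$.
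\end{lemma}

We also need a bound for binomial series.

\begin{lemma}\label{lem:binom}
Let $R,\delta\geq 1$ be integers, and let $P,Q\in K[z]$ have degree at most $\delta$
and constant term $1$. There are real numbers $\Lambda_w\geq 1$ with
\[ \sum_w N_w\log\Lambda_w\leq h(P)+h(Q)+\log(4\delta R^2) \]
such that, for all integers $0\leq a\leq R$ and $i\geq 0$, the coefficient of $z^i$ in
$(P/Q)^{a/R}\in 1+zK[[z]]$ has $w$-adic absolute value at most $\Lambda_w^i$.
\end{lemma}

\begin{proof}
Put $H_w:=\max\{\|P\|_w,\|Q\|_w\}$. The series is a product of at most $2\delta$ series
$(1-\gamma z)^{\pm a/R}$. If $w$ is archimedean, then $|\gamma|_w\leq 2H_w$ and
$|\binom{\pm a/R}{i}|_w\leq 1$, so we may take $\Lambda_w:=4\delta H_w$.
Otherwise $|\gamma|_w\leq H_w$ and $|\binom{\pm a/R}{i}|_w\leq|R|_w^{-2i}$,
so we may take $\Lambda_w:=|R|_w^{-2}H_w$.
\end{proof}

\subsection{Misiurewicz polynomials}
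Let $a_i(c):=f_{d,c}^i(0)\in\ZZ[c]$, and let $\nu(n):=\sum_{\ell|n}\mu(n/\ell)d^{\ell}$,
so that $d\leq\nu(n)\leq d^n$.
The \emph{Gleason polynomial} $G_n:=\prod_{\ell|n}a_\ell^{\mu(n/\ell)}$ is a monic
factor of $a_n$ in $\ZZ[c]$, of degree $\nu(n)/d$.
For $m\geq 2$ and a $d$-th root of unity $\zeta\neq 1$, the \emph{Misiurewicz polynomial} is
\begin{equation}\label{eq:mis}
G^{\zeta}_{m,n}:=\prod_{\ell|n}\big(a_{m+\ell-1}-\zeta a_{m-1}\big)^{\mu(n/\ell)}\cdot
\begin{cases} G_n^{-1} & \text{if } n\mid m-1,\\ 1 & \text{if } n\nmid m-1.\end{cases}
\end{equation}
It is a monic polynomial in $\ZZ[\zeta][c]$ with simple roots. These roots are
the parameters of type $(m,n)$ for which $a_{m+n-1}=\zeta a_{m-1}$, and every
Misiurewicz parameter is a root of some $G^\zeta_{m,n}$; see \cite[Sections~1--2]{BeGo}.

Put $q':=d^{m-1}-1$ if $n\mid m-1$, and $q':=d^{m-1}$ otherwise.
If $d$ is a power of $p$, then by \cite[Theorem~1.1]{BeGo}, each root $c$ of
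$G^\zeta_{m,n}$ satisfies
\begin{equation}\label{eq:val}
|a_n(c)|_v^{q'}=|1-\zeta|_v\quad\text{at every place } v|p .
\end{equation}

Finally, for all $d\geq 2$ and $n\geq 1$, the \emph{dynatomic curve}
$\Phi_{f_{d,c},n}(x)=0$ in the $(c,x)$-plane is irreducible over $\CC$.
This goes back to Bousch \cite{Bou}; see \cite{GO} for a proof in every degree.
The function $c$ has degree $\nu(n)$ on this curve.

\section{Perfect powers and separated heights}\label{sec:power}

In the next theorem, it is essential that the lower bound for $E$ depends on neither
$K$ nor $\delta$.

\begin{thm}\label{thm:power}
Fix $v\in M_k$, a real number $0<\eta\leq 1$, integers $s,\delta\geq 1$,
and integers $R\geq E\geq 2(15/\eta)^s$. Let $K$ be any finite extension of $k$.
Consider tuples $(\xi_j,P_j,Q_j)_{1\leq j\leq s}$, where $\xi_j\in k^{\times}$,
and where $P_j,Q_j\in k[z]$ have degree at most $\delta$ and constant term $1$.
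There is no infinite sequence of such tuples along which all of the following hold:
\begin{itemize}
\item[(a)] $h(\xi_1)\to\infty$, and $h(\xi_{j+1})/h(\xi_j)\to\infty$ for $j<s$;
\item[(b)] $h(P_j)+h(Q_j)=o(h(\xi_j))$ for each $j$;
\item[(c)] $N_v\log|\xi_j|_v\leq-\eta\,h(\xi_j)$ for each $j$;
\item[(d)] $P_s/Q_s$ has a zero in $\kbar$ whose order is at most $R/E$;
\item[(e)] $\prod_j P_j(\xi_j)/Q_j(\xi_j)$ is an $R$-th power in $K^{\times}$.
\end{itemize}
\end{thm}

\begin{proof}
Assume that such a sequence exists. We may enlarge $K$ so that it contains the
group $\boldsymbol\mu_R$ of $R$-th roots of unity.
Choose an integer $\ell$ with $2^{\ell}\geq 2[K:\QQ]^2$, and put
$\sigma:=s\ell$ and $\lambda:=4/\eta$.
Let $0<\eps\leq\eta/6$ be small. Implied constants below depend only on
$v,\eta,s,\delta,E,R$, and $K$.

\smallskip
\textbf{Step 1}: Choice of points.
Select $\ell$ tuples from the sequence, each far beyond the previous one, and list their
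entries consecutively as $(\xi_j,P_j,Q_j)_{1\leq j\leq\sigma}$.
Write $h_j:=h(\xi_j)$, and let $\Lambda_{j,w}$ be the numbers defined for
$(P_j,Q_j)$ in the proof of Lemma~\ref{lem:binom}; they depend only on the place of $k$
below $w$. By (a) and (b), we can arrange that
\begin{equation}\label{eq:sep}
\eps h_1\geq 1,\qquad h_j\leq\eps h_{j+1},\qquad
\sum_w N_w\log\Lambda_{j,w}\leq\eps h_j .
\end{equation}
Together with (c), this gives
\begin{equation}\label{eq:small}
N_v\log\big(4\Lambda_{j,v}|\xi_j|_v\big)\leq-\tfrac12\eta h_j .
\end{equation}
For $1\leq i\leq\ell$, define a power series $g_i$ in $z=(z_1,\ldots,z_\sigma)$,
and choose $t_i\in K^\times$, by
\[
g_i(z):=\prod_j\Big(\frac{P_j(z_j)}{Q_j(z_j)}\Big)^{1/R},\qquad
t_i^R=\prod_j\frac{P_j(\xi_j)}{Q_j(\xi_j)},
\]
where both products are over $(i-1)s<j\leq is$.
By \eqref{eq:small}, each $g_i$ converges $v$-adically at $\xi=(\xi_1,\ldots,\xi_\sigma)$.
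For each place $w|v$ of $K$, fix a $k$-embedding $K\hookrightarrow\Cv$ inducing $w$.
There is then $\theta_w\in\boldsymbol\mu_R^{\ell}$ such that
$t_i=\theta_{w,i}\,g_i(\xi)$ under this embedding, for all $i$.

From now on, $W$ is a real number that is sufficiently large in terms of all of these
choices, and $L_j:=\lfloor W/h_j\rfloor$. Note that $L_j\leq\eps W$.

\smallskip
\textbf{Step 2}: The auxiliary polynomial.
We look for a nonzero polynomial
\[
A(z,T)=\sum_{\ba\in\{0,\ldots,E-1\}^{\ell}}A_{\ba}(z)\,T^{\ba}\in\ZZ[z,T_1,\ldots,T_\ell],
\qquad \deg_{z_j}A\leq L_j,
\]
such that, for every $w|v$, the series
$F_w(z):=A(z,\theta_{w,1}g_1,\ldots,\theta_{w,\ell}g_\ell)$
contains no monomial $z^I$ with $\sum_j I_jh_j<\lambda\sigma W$.
Comparing with the volume of a simplex, the number of these $I$ is at most
\[
\frac{\big((\lambda+1)\sigma W\big)^{\sigma}}{\sigma!\,h_1\cdots h_\sigma}
\leq\Big(\frac{15}{\eta}\Big)^{s\ell}\prod_j\frac{W}{h_j}
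\leq\frac{E^{\ell}}{2[K:\QQ]^2}\prod_j(L_j+1).
\]
There are at most $[K:\QQ]$ places $w|v$, and there are $E^\ell\prod_j(L_j+1)$ unknowns.
At any place $w'$ of $K$, the coefficients of our equations are bounded by
$\prod_j\Lambda_{j,w'}^{\lambda\sigma W/h_j}$, so each equation has height $O(\eps W)$
by \eqref{eq:sep}. Lemma~\ref{lem:siegel} thus provides $A$, with
$\log\|A\|_1=O(\eps W)$, where $\|A\|_1$ is the sum of the absolute values of the coefficients.

\smallskip
\textbf{Step 3}: Nonvanishing.
The products $g^{\ba}=g_1^{a_1}\cdots g_\ell^{a_\ell}$ with $0\leq a_i<E$ are linearly
independent over $\kbar(z)$. To see this, embed $\kbar$ in $\CC$, and continue
analytically along a loop in the variable $z_{is}$ that encircles only the zero
given by (d), say of order $o_i\leq R/E$. This multiplies $g^{\ba}$ by
$\exp(2\pi\sqrt{-1}\,a_io_i/R)$, and these $\ell$ multipliers determine $\ba$.

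The product $\prod_{\theta\in\boldsymbol\mu_R^\ell}A(z,\theta T)$ is a polynomial over
$\ZZ$ in $z$ and $T_1^R,\ldots,T_\ell^R$, of degree at most $R^\ell$ in each $T_i^R$.
Therefore
\[
\calN(z):=\prod_{j=1}^{\sigma}Q_j(z_j)^{R^{\ell}}\cdot
\prod_{\theta\in\boldsymbol\mu_R^{\ell}}A\big(z,\theta g(z)\big)
\]
is a polynomial, and it is nonzero by the previous paragraph.
Its degree in $z_j$ is at most $D_j:=2R^{\ell}L_j$, and $h(\calN)=O(\eps W)$.
By \eqref{eq:sep}, Lemma~\ref{lem:roth} applies with some $\vartheta=O(\eps)$.

Let $\tilde g_i(y)$ be defined like $g_i$, but from the polynomials
$P_j(\xi_j+y_j)/P_j(\xi_j)$ and $Q_j(\xi_j+y_j)/Q_j(\xi_j)$.
Then $(t_i\tilde g_i(y))^R$ is the rational function $g_i^R$ evaluated at $\xi+y$, and hence
\[ \tilde F(y):=A\big(\xi+y,\,t_1\tilde g_1(y),\ldots,t_\ell\tilde g_\ell(y)\big) \]
divides $\calN(\xi+y)$ in $K[[y]]$. It follows that $\tilde F$ contains a term $\gamma y^J$ with
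\begin{equation}\label{eq:index}
\gamma\in K^{\times}\quad\text{and}\quad\sum_jJ_jh_j=O(\eps'W),
\qquad\text{where }\eps':=\eps^{2^{1-\sigma}}\geq\eps .
\end{equation}

\smallskip
\textbf{Step 4}: The product formula.
The translated polynomials of Step~3 have height $O(h_j)$, so Lemma~\ref{lem:binom}
attaches to them numbers $\tilde\Lambda_{j,w}$ with $\sum_wN_w\log\tilde\Lambda_{j,w}=O(h_j)$.
Put $C_w:=2^{L_1+\cdots+L_\sigma}\|A\|_1$ for archimedean $w$, and $C_w:=1$ otherwise,
so that $\log C_w=O(\eps W)$. Expanding $\tilde F$ shows that at every place $w$ of $K$,
\[
|\gamma|_w\leq C_w\prod_{i=1}^{\ell}\max\{1,|t_i|_w\}^{E}
\prod_{j=1}^{\sigma}\max\{1,|\xi_j|_w\}^{L_j}\tilde\Lambda_{j,w}^{J_j}.
\]
The right side is at least $1$, and the $t_i$ do not depend on $W$. By \eqref{eq:index}, we obtain
\begin{equation}\label{eq:away}
\sum_{w\nmid v}N_w\log|\gamma|_w\leq\sigma W+O(\eps'W).
\end{equation}

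Now let $w|v$. Then $\tilde F$ is the Taylor expansion at $\xi$ of
$F_w=\sum_Ic_Iz^I$, so that $\gamma=\sum_I\binom{I}{J}c_I\,\xi^{I-J}$.
We have $\binom IJ\leq 2^{I_1+\cdots+I_\sigma}$ and $|c_I|_w\leq C_w\prod_j\Lambda_{j,v}^{I_j}$.
Summing a geometric series gives
\[
|\gamma|_w\leq 2^{\sigma}C_w\prod_j|\xi_j|_v^{-J_j}\cdot
\max_{c_I\neq0}\prod_j\big(4\Lambda_{j,v}|\xi_j|_v\big)^{I_j}.
\]
Here $-N_v\log|\xi_j|_v\leq h_j$, and $c_I\neq 0$ forces $\sum_jI_jh_j\geq\lambda\sigma W$.
Since $\sum_{w|v}N_w=N_v$ and $\eta\lambda/2=2$, estimates \eqref{eq:small} and \eqref{eq:index} yield
\begin{equation}\label{eq:atv}
\sum_{w|v}N_w\log|\gamma|_w\leq-2\sigma W+O(\eps'W).
\end{equation}
Adding \eqref{eq:away} and \eqref{eq:atv}, we get $0\leq-\sigma W+O(\eps'W)$,
which is false if $\eps$ was chosen small enough.
\end{proof}

\section{Units along a wandering orbit}\label{sec:orbit}

The following statement is designed to cover both generalized dynatomic polynomials
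and the two cases of equation~\eqref{eq:mis}.

\begin{thm}\label{thm:orbit}
Let $f\in k[z]$ have degree $d\geq 2$, let $\beta\in k$ be a point that is not preperiodic,
and put $b_i:=f^i(\beta)$. Let $\Psi\in k[Y,X]$ be a nonconstant factor of
$(f(Y)-f(X))/(Y-X)$. For $M\geq 0$ and $n\geq 1$, define
\[ U_{M,n}:=\prod_{\ell|n}\Psi(b_{M+\ell},b_M)^{\mu(n/\ell)}\in k^{\times}. \]
Then for each $r\geq 1$, there are only finitely many pairs $(M,n)$ with $\omega(n)\leq r$ such that
\begin{itemize}
\item $U_{M,n}$ is an $S$-unit, or
\item $n\leq M$ and $U_{M,n}/\Phi_{f,n}(\beta)$ is an $S$-unit.
\end{itemize}
\end{thm}

\begin{proof}
Suppose that there is an infinite sequence of such pairs. We are free to enlarge $S$ and
to pass to subsequences. In particular, we assume that all $b_i$ are $S$-integers,
and that $n$ either is constant or tends to infinity.
The top homogeneous part of $\Psi$ divides $Y^d-X^d$, so $\Psi$ contains the monomial
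$Y^{\deg\Psi}$.

\smallskip
\textbf{Case 1}: $n$ is constant.
We may assume that $\Phi_{f,n}(\beta)$ is an $S$-unit. The rational function
$\Theta(X):=\prod_{\ell|n}\Psi(f^\ell(X),X)^{\mu(n/\ell)}$ has a pole of order
$\nu(n)\deg\Psi$ at infinity, so it has a zero $\gamma\in\kbar$.
We can choose $\gamma$ so that $f^{-2}(\gamma)$ has more than one element.
Indeed, this is automatic unless $f$ is conjugate to $z^d$ with $\gamma$ corresponding to $0$.
For $f=z^d$, the function $\Theta$ is a constant times a product of polynomials
$\Phi_{f,n}(\zeta X)$ with $\zeta^d=1$, and these have nonzero roots.

Write $\Theta\circ f^2$ in lowest terms, and enlarge $S$ so that the numerator and
denominator have $S$-integral coefficients and unit resultant.
The numerator has at least two distinct roots, and it takes $S$-unit values at the
infinitely many $S$-integers $b_{M-2}$. This contradicts the Siegel--Mahler
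theorem on the unit equation \cite[Chapter~5]{BoGu}.

\smallskip
\textbf{Case 2}: $n\to\infty$.
Our $S$-unit is a product of at most $2^{r+1}$ factors $\Psi'(b_i,b_{i'})^{\pm1}$,
where $i>i'\geq 0$ and $\Psi'$ is either $\Psi$ or $Y-X$. Call $i$ the \emph{level} of the factor.
The factor $\Psi(b_{M+n},b_M)$ has level $M+n$, and all others have level at most $M+n/2$.

Pass to a subsequence along which the number of factors, the polynomials $\Psi'$, and the
signs are fixed, and along which each index $i$ or $i'$, as well as each difference
of two indices, is either constant or tends to $\pm\infty$.
Factors of constant level are constant, and we discard them by enlarging $S$.
Sort the others into $s\geq 1$ classes, two factors being in the same class when their
levels have constant difference. We number the classes by increasing level, so that
class $s$ consists of $\Psi(b_{M+n},b_M)$ alone.

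Among the indices occurring in class $j$, let $i_j$ be the least one whose difference from
the levels of that class is constant. Then $i_1\to\infty$ and $i_{j+1}-i_j\to\infty$.
Up to its exponent $\pm1$, each factor in class $j$ is the value at $X=b_{i_j}$ of a polynomial
\[
\Psi'\big(f^{u}(X),f^{u'}(X)\big)\quad\text{or}\quad\Psi'\big(f^{u}(X),b_{i'}\big),
\]
where $u$ and $u'$ are constant, with $u>u'\geq 0$ in the first case, and with $u\geq 0$ and
$i_j-i'\to\infty$ in the second. In both cases the degree and the leading coefficient
are constant, and by \eqref{eq:escape} the height is $o(d^{i_j})$.
Thus the product over class $j$ is $\Theta_j(b_{i_j})$, where $\Theta_j$ is a quotient of
two polynomials with these three properties. In particular, $\Theta_s(X)=\Psi(X,b_M)$.

Take $v$ and $\eta$ as in \eqref{eq:escape}. Fix an integer $E\geq 2(15/\eta)^s$,
and then an integer $a$ for which $R:=d^a\geq 2^dE$. Put $\xi_j:=1/b_{i_j-a}$.
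Since $f^a$ has degree $R$, we can write
\[ \Theta_j\big(f^a(Y)\big)=\gamma_j\,Y^{Re_j}\,\frac{P_j(1/Y)}{Q_j(1/Y)}, \]
where $\gamma_j\in k^\times$ and $e_j\in\ZZ$ are constant, $Q_s=1$, and $P_j,Q_j\in k[z]$
have constant term $1$, bounded degree, and height $o(d^{i_j})$.
Conditions (a)--(c) of Theorem~\ref{thm:power} follow from \eqref{eq:escape}.
Condition (e) holds for the field $K$ generated over $k$ by the $R$-th roots of the
$\gamma_j$ and of all $S$-units. This is a number field, as the $S$-unit group is finitely generated.

It remains to check (d). The polynomial $\Psi(f^a(Y),b_M)$ divides $f^{a+1}(Y)-b_{M+1}$.
No root of the latter is preperiodic, so the orbit of a root meets each critical point
of $f$ at most once. As $f$ has $d-1$ finite critical points counted with multiplicity,
each root has multiplicity at most $2^{d-1}\leq R/E$.
Moreover, $\Psi(f^a(Y),b_M)$ has degree at least $R>2^{d-1}$, so it has a nonzero root.
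The reciprocal of this root is the required zero of $P_s$.
We have contradicted Theorem~\ref{thm:power}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynatomic}]
For $\Psi=(f(Y)-f(X))/(Y-X)$, we have $U_{m-1,n}=\Phi_{f,m,n}(\beta)$,
so the first assertion is part of Theorem~\ref{thm:orbit}.
For the second, enlarge $S$ so that $\beta$ and the coefficients of $f$ are $S$-integers,
and the leading coefficient of $f$ is an $S$-unit. Then $\Phi_{f,m,n}$ has $S$-unit leading
coefficient, and its roots are integral outside $S$. If they are all $S$-integral relative
to $(\beta)$, then $\Phi_{f,m,n}(\beta)$ is an $S$-unit.
\end{proof}

\section{Galois orbits of Misiurewicz parameters}\label{sec:galois}

\begin{thm}\label{thm:irred}
Let $d=p^e$, let $\zeta\neq1$ be a $d$-th root of unity, and let $\kappa$ be the degree of
the Galois closure of $k$ over $\QQ$. Suppose that $m\geq 8+2\log_2\kappa$, and that
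either $p$ is unramified in $k$ or $n\nmid m-1$.
Then $G^\zeta_{m,n}$ is irreducible over $k(\zeta)$.
\end{thm}

We keep these hypotheses for the whole section, and we write
\[ G:=G^\zeta_{m,n},\qquad M:=m-1,\qquad q:=d^M,\qquad \nu:=\nu(n),\qquad\pi:=1-\zeta . \]
Let $k_1$ be the Galois closure of $k(\zeta)$ over $\QQ$. Fix an embedding
$\Qbar\hookrightarrow\CC_p$, let $v$ be the resulting place of $k_1$, and let a bar denote
reduction. Since $p$ is totally ramified in $\QQ(\zeta)$ and $[k_1:\QQ(\zeta)]\leq\kappa$,
we have $N_v\geq1/\kappa$.

Modulo $p$, we have $a_i\equiv c+c^d+\cdots+c^{d^{i-1}}$. Hence
\begin{equation}\label{eq:modp}
a_{M+\ell}-\zeta a_M\equiv a_\ell^{\,q}\quad\text{and}\quad G\equiv G_n^{\,q'}\pmod{\pi}.
\end{equation}
As $a_n'\equiv1$, the set $\calR$ of roots of $G_n$ in $\overline{\FF}_p$ has $\nu/d$ elements,
and exactly $q'$ roots of $G$ reduce to each of them.
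The map $u\mapsto u^d$ permutes $\calR$, and its $n$-th iterate is the identity there.

\begin{lemma}\label{lem:inertia}
Any two roots of $G$ with the same reduction are conjugate over $k_1$.
\end{lemma}

\begin{proof}
Let $L$ be the maximal unramified extension of $\QQ_p(\zeta)$, which has uniformizer $\pi$.
The group $\Gamma:=\Gal(\overline L/L)$ acts on the $q'$ roots of $G$ with a given
reduction, and the action is transitive by \eqref{eq:val}.
If $p$ is unramified in $k$, then $k_1\subseteq L$ and we are done.

Otherwise $q'=q$. Let $c$ be one of these roots, and let $F:=a_{M+n}-\zeta a_M$.
By \eqref{eq:modp}, the polynomial $F$ also has exactly $q$ roots with reduction $\bar c$,
so they are the roots of $G$ with that reduction.
Since $a_n$ is additive modulo $p$ and $F(c)=0$, we have $F(c+T)\equiv a_n(T)^q\pmod\pi$.
In addition,
\[ F'=\pi+d\big(a_{M+n-1}^{d-1}a_{M+n-1}'-\zeta a_{M-1}^{d-1}a_{M-1}'\big), \]
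and the expression in parentheses reduces to $0$ at $c$. Thus $|F'(c)|_v=|\pi|_v$.
The Newton polygon of $F(c+T)$ now shows that every other root $c'$ with reduction $\bar c$
satisfies $|c-c'|_v^{q-1}=|\pi|_v$.
Together with \eqref{eq:val}, this gives $[L(c,c'):L]\geq q(q-1)$, so $\Gamma$ acts
doubly transitively. The normal subgroup $\Gal(\overline L/k_1L)$ therefore acts either
transitively or trivially, and it cannot act trivially because its index is at most $\kappa<q$.
\end{proof}

For a root $c$ of $G$ and $i\in\ZZ/n\ZZ$, let $z_i(c):=a_j(c)$, where $j\geq m$ and $j\equiv i$.
These are the $n$ points of the cycle on which the critical orbit lands. Define
\[ Z:=\{(c,z_i(c)) : G(c)=0,\ i\in\ZZ/n\ZZ\}. \]
For $u\in\calR$, the \emph{cluster} $Z_u$ is the set of $(c,x)\in Z$ such that $f_{d,c}(x)-x$
reduces to $u$. If $x=z_i(c)$, then this reduction is $\bar c^{\,d^i}$.
Hence $Z$ is the disjoint union of $\nu/d$ clusters, each having $B:=nq'$ points.

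We regard $c$ and $x_i:=f_{d,c}^i(x)$, for $0\leq i<n$, as functions on $Z$,
of \emph{weights} $d$ and $1$ respectively. The weight $\wt(F)$ of a polynomial $F$ in these
variables is the largest weight of a monomial in it.
The next two lemmas show that such polynomials separate the points of $Z$ efficiently,
although they vary little on each cluster.

\begin{lemma}\label{lem:interp}
Let $\Omega\subseteq Z$. Every function $\Omega\to\Qbar$ is the restriction of a polynomial
in $x_0,\ldots,x_{n-1}$ of degree at most $n(d-1)+d|\Omega|/\nu$.
\end{lemma}

\begin{proof}
Let $C\subseteq\PP^n$ be defined by homogenizing the $n-1$ equations
$x_{i+1}-x_i^d=x_1-x_0^d$, where $1\leq i<n$ and indices are read modulo $n$.
Via $c=x_1-x_0^d$, its affine part is the curve $f_{d,c}^n(x)=x$.
It has finitely many points at infinity, and the coordinate $x_0$ vanishes at none of them.
So $C$ is a complete intersection curve. Its dualizing sheaf is
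$\calO_C(n(d-1)-d-1)$, and all sections of $\calO_C(t)$ come from forms of degree $t$.

The points of $Z$ are smooth points of $C$, since their multipliers are divisible by $p$
and hence differ from $1$. They lie on the irreducible component $Y$ that is the closure
of the dynatomic curve. The polar divisor of $c$ on $Y$ is $d$ times the hyperplane
section at infinity, so $\deg Y=\nu/d$.

Let $t:=\lfloor n(d-1)+d|\Omega|/\nu\rfloor$, and let $\mathcal L:=\calO_C(n(d-1)-d-1-t)$.
By Serre duality, the cokernel of the restriction map
$H^0(C,\calO_C(t))\to\Qbar^{\,\Omega}$ is dual to the cokernel of
$H^0(C,\mathcal L)\to H^0(C,\mathcal L(\Omega))$.
But $\mathcal L(\Omega)$ has negative degree on $Y$. Each of its sections therefore
vanishes on $Y$, and so is a section of $\mathcal L$. Both cokernels are zero.
\end{proof}

\begin{lemma}\label{lem:disk}
Let $\rho:=p^{1/d}$, let $u\in\calR$, and let $F\in\ZZ[c,x_0,\ldots,x_{n-1}]$.
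There are $F_{u,j}\in\CC_p$ with $|F_{u,j}|_v\leq\rho^{\wt(F)-j}$ such that the value of
$F$ at each point $(c,x)\in Z_u$ is $\sum_{j\geq0}F_{u,j}x^j$.
\end{lemma}

\begin{proof}
Let $\calO$ be the ring of power series in $y$ over $\CC_p$ that converge and have
norm at most $1$ on the disk $|y|_v\leq\rho$. Put $c=y+w-y^d$, so that the polynomials
$W_i(y,w):=f_{d,c}^i(y)-y$ satisfy
\[ W_0=0,\qquad W_{i+1}=w+W_i^d+\sum_{j=1}^{d-1}\binom dj y^{d-j}W_i^j . \]
Each $\binom dj y^{d-j}$ in the sum has norm at most $\rho^{d-1}/p<1$. By induction,
$W_i\in\calO[w]$, and the coefficients of $W_i-a_i(w)$ have norm less than $1$.

Now $u$ is a simple root of $a_n$ modulo $p$. By Hensel's lemma, there is $w(y)\in\calO$,
at distance less than $1$ from a constant lifting $u$, with $W_n(y,w(y))=0$.
If $(c,x)\in Z_u$, then $f_{d,c}(x)-x$ and $w(x)$ are both roots of $W_n(x,\cdot)$ reducing to $u$,
so they are equal. Thus, on $Z_u$, the functions $c$ and $x_i$ are the values at $y=x$ of
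the series $y+w(y)-y^d$ and $y+W_i(y,w(y))$, whose norms are at most $\rho^d$ and $\rho$.
Substituting these into $F$ gives a series of norm at most $\rho^{\wt(F)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irred}]
Suppose that $G$ is reducible over $k_1$, and let $O$ be the set of roots of a nonconstant
factor of degree at most $\frac12\deg G$. By Lemma~\ref{lem:inertia}, the set $O$ consists
of all roots of $G$ whose reductions lie in some subset $\calR'\subseteq\calR$,
where $0<|\calR'|\leq\nu/(2d)$. Put
\[ \Omega:=\bigcup_{u\in\calR'}Z_u\qquad\text{and}\qquad D:=|\Omega|\leq\frac{B\nu}{2d}. \]
Choose $\phi\in\Gal(\Qbar/\QQ(\zeta))$ that preserves $|\cdot|_v$ and induces $u\mapsto u^d$
on the residue field. Then $\Omega$ consists of the points $(c,z_i(c))$ with $0\leq i<n$ and
$c\in\phi^{-i}(O)$. Because $k_1/\QQ$ is Galois, each $\phi^{-i}(O)$ is stable under
$\Gal(\Qbar/k_1)$, and therefore so is $\Omega$.

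For $j\geq 0$ with base-$d$ expansion $\sum_i j_id^i$, let $A_j(c):=\prod_ia_{i+1}(c)^{j_i}$,
a monic polynomial of degree $j$. Using the relations $x_i^d=x_{i+1}-c$, every polynomial
of degree at most $t$ in the $x_i$ agrees on $Z$ with a linear combination of polynomials
\begin{equation}\label{eq:basis}
A_j(c)\,x_0^{e_0}\cdots x_{n-1}^{e_{n-1}},\qquad 0\leq e_i<d,
\end{equation}
of weight at most $t$. Applying Lemma~\ref{lem:interp} to subsets of $\Omega$ of sizes
$b=1,\ldots,D$ in turn, we find polynomials $F_1,\ldots,F_D$ of the form \eqref{eq:basis}
that are linearly independent on $\Omega$, with $\wt(F_b)\leq n(d-1)+db/\nu$. In particular,
\begin{equation}\label{eq:weights}
\wt(F_b)\leq n(d-1)+\frac B2
\quad\text{and}\quad
\sum_{b=1}^D\wt(F_b)\leq D\Big(n(d-1)+\frac B4+\frac12\Big).
\end{equation}
The determinant $\Delta:=\det(F_b(P))_{P\in\Omega,\,1\leq b\leq D}$ is a nonzero algebraic
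integer, and $\Delta^2\in k_1$.

We first bound $\Delta$ at $v$. By Lemma~\ref{lem:disk}, the row of a point $(c,x)\in Z_u$ is
$\sum_jx^j\mathbf r_{u,j}$, where $|x|_v\leq1$ and the $b$-th entry of the vector
$\mathbf r_{u,j}$ has absolute value at most $\rho^{\wt(F_b)-j}$. Expand $\Delta$ by
multilinearity. A term vanishes unless the $B$ rows of each cluster use distinct values of $j$,
and such values add up to at least $B(B-1)/2$. By \eqref{eq:weights}, therefore,
\begin{equation}\label{eq:padic}
\log|\Delta|_v\leq\Big(\sum_b\wt(F_b)-\frac{D(B-1)}2\Big)\log\rho
\leq-D\Big(\frac B4-nd\Big)\frac{\log p}{d}.
\end{equation}

Next let $w$ be archimedean. Every point of a bounded critical orbit of $f_{d,c}$ has
absolute value at most $2^{1/(d-1)}$. By \eqref{eq:weights}, the indices $j$ in
\eqref{eq:basis} that we have used are less than $d^{M+n}$, so all entries of the matrix
are bounded by $2^{M+2n}$. Since $D\leq d^{M+2n}$, Hadamard's inequality gives
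\begin{equation}\label{eq:arch}
\log|\Delta|_w\leq\tfrac32D(M+2n)\log d\leq\tfrac32Dn(M+2)\,e\log p .
\end{equation}

At all remaining places, $|\Delta|_w\leq1$. We have $N_v\geq1/\kappa$ and $B\geq n(d^M-1)>4nd$,
so the product formula, \eqref{eq:padic}, and \eqref{eq:arch} imply that
\[ d^{M-1}\leq 5+6\kappa e(M+2). \]
Write $M=7+j$. By hypothesis $\kappa\leq2^{j/2}$, and also $M+2\leq9\cdot2^{j/2}$.
The right side is thus at most $59e\cdot2^j<64^e\,2^j\leq d^{M-1}$, which is a contradiction.
\end{proof}

\section{Finiteness of integral Misiurewicz points}\label{sec:finite}

It remains only to combine Theorems~\ref{thm:orbit} and~\ref{thm:irred}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a $d$-th root of unity $\zeta\neq1$. It suffices to show that only finitely many of the
polynomials $G^\zeta_{m,n}$, with $(m,n)$ as in the statement, have a root that is
$S$-integral relative to $(\alpha)$.
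Let $k':=k(\alpha,\zeta)$, and let $S'\subseteq M_{k'}$ consist of the places above $S$
and the places at which $|\alpha|_v>1$.

Suppose that $G^\zeta_{m,n}$ has such a root. By Theorem~\ref{thm:irred}, all of its roots
are conjugate over $k$, so all of them are $S$-integral relative to $(\alpha)$.
They are also algebraic integers. Hence $|\alpha-c|_v=1$ for every root $c$ and every
place $v$ not above $S'$, and so $G^\zeta_{m,n}(\alpha)$ is an $S'$-unit.

Apply Theorem~\ref{thm:orbit} over $k'$, with $f=f_{d,\alpha}$, $\beta=0$, and $\Psi=Y-\zeta X$.
The point $\beta$ is not preperiodic, because $\alpha$ is not PCF.
By \eqref{eq:mis}, the number $G^\zeta_{m,n}(\alpha)$ equals $U_{m-1,n}$ if $n\nmid m-1$,
and it equals $U_{m-1,n}/\Phi_{f,n}(0)$ if $n\mid m-1$, in which case $n\leq m-1$.
Thus only finitely many types $(m,n)$ can occur.
\end{proof}

\section{The remaining cases}\label{sec:conj}

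Theorem~\ref{thm:main} falls short of \cite[Conjecture~1.2]{BI} in two ways.
The first comes from Theorem~\ref{thm:irred}. That theorem says nothing about degrees
that are not prime powers, about short tails (including periodic critical points),
or about the types with $n\mid m-1$ when $p$ ramifies in $k$.
The argument of Section~\ref{sec:finite} applies in any degree, to all types with
$\omega(n)\leq r$ for which $G^\zeta_{m,n}$ is irreducible over $k(\zeta)$.
For $k=\QQ$, irreducibility is expected for every type \cite{BeGo}.

The second is the bound on $\omega(n)$. In Theorem~\ref{thm:power}, the exponent $R$
must be exponentially large in the number $s$ of factors, and it must also stay fixed
along the sequence, so that all $R$-th roots lie in one field $K$.
We do not know how to let $s$ grow. We expect the following, which for $\Psi=(f(Y)-f(X))/(Y-X)$
is essentially a weak form of the conjecture of Ingram and Silverman \cite{IS,FG}.

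\begin{conj}\label{conj:allperiods}
Theorem~\ref{thm:orbit} remains true without the condition $\omega(n)\leq r$.
\end{conj}

By Section~\ref{sec:finite}, Conjecture~\ref{conj:allperiods} would remove the same
condition from Theorem~\ref{thm:main}.

\end{document}
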